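\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{variant}[equation]{Variant}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shG}{\mathscr{G}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shR}{\mathscr{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

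\begin{document}

\title[Direct images and arbitrary ample line bundles]{Direct images of pluricanonical bundles and arbitrary ample line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Popa and Schnell proved a Fujita-type theorem for $f_*\omega_X^{\otimes k}$ twisted by powers of an ample and globally generated line bundle $L$. We show that one copy of the canonical bundle of the base can replace the global generation of $L$: if $Y$ is smooth of dimension $n$ and $L$ is ample, then $f_*\omega_X^{\otimes k}\otimes\omega_Y\otimes L^{\otimes l}$ is generated at every point for $l\ge k(n+1)+O(n^2/\log^2 n)$. Without the canonical twist, the error term is $O_n(\tau^{1-1/n})$ when $\tau\ge1$ and $\tau L-K_Y$ is nef, and this exponent is optimal.
\end{abstract}

\maketitle

\subsection{Introduction}
This paper gives effective global generation statements for direct images of pluricanonical bundles that hold for every morphism, for every ample line bundle, and at every point of the base. They come from combining a freeness criterion in terms of successive minima with a lower bound for the successive minima of adjoint divisors. We work over $\CC$, and write $H_n=1+\frac12+\dots+\frac1n$.

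\medskip
\noindent
{\bf Fujita-type statements.}
Our starting point is the following result.

\begin{theorem}[{Popa--Schnell, \cite[Theorem 1.4]{PS}}]\label{PS}
Let $f\colon X\to Y$ be a morphism from a smooth projective variety to a projective variety of dimension $n$, and let $L$ be ample and globally generated on $Y$. Then $f_*\omega_X^{\otimes k}\otimes L^{\otimes l}$ is globally generated whenever $k\ge1$ and $l\ge k(n+1)$.
\end{theorem}

For smooth $Y$, they conjectured that ampleness of $L$ is enough \cite[Conjecture 1.3]{PS}. For surjective $f$, effective generation over an open subset of $Y$ was obtained by Dutta \cite{Dutta}, Deng \cite{Deng}, Dutta--Murayama \cite{DM} and Iwai \cite{Iwai}. Ejiri \cite{Ejiri} proved generation everywhere for $l\ge k(jn+1)$ when $L^{\otimes j}$ is free, but $j$ is not bounded in terms of $n$. Fujita's freeness conjecture itself has recently been proved \cite{OpenAI}, following a linear bound by Han \cite{Han}. It allows one to apply Theorem \ref{PS} to $\omega_Y\otimes L^{\otimes n+2}$, at the price of $k(n+1)$ copies of $\omega_Y$ and $k(n+1)(n+2)$ copies of $L$.

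Some contribution from $\omega_Y$ is unavoidable. If $f$ normalizes a curve of the kind used by Miranda to produce small Seshadri constants, then no $l$ depending only on $n$ and $k$ makes $f_*\omega_X^{\otimes k}\otimes L^{\otimes l}$ globally generated; see \S\ref{sec:effective}. Our main result says that one copy is always enough.

\begin{theorem}\label{main}
Let $f\colon X\to Y$ be a morphism of smooth projective varieties, with $\dim Y=n\ge1$, let $L$ be an ample line bundle on $Y$, and let $k\ge1$. Then
$$f_*\omega_X^{\otimes k}\otimes\omega_Y\otimes L^{\otimes l}$$
is globally generated for $l\ge k(n+1)+5N(N+1)$. Here one may take $N=n$, or any integer $N\ge7$ with $NH_N\ge4n$.
\end{theorem}

The second choice makes the error term $O(n^2/\log^2n)$. The coefficient of $k$ is optimal, as the identity of $\PP^n$ shows. We do not know whether the error term can be made linear in $n$, but its exponent drops if more copies of $\omega_Y$ are allowed.

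\begin{variant}\label{several}
In the setting of Theorem \ref{main}, for every integer $a\ge1$ the sheaf $f_*\omega_X^{\otimes k}\otimes\omega_Y^{\otimes a}\otimes L^{\otimes l}$ is globally generated for
$$l\ge(k+a-1)(n+1)+5an(n+1)^{1/a}.$$
\end{variant}

These statements follow from two technical results. Let $M$ be an ample $\QQ$-divisor on a projective variety $Y$ of dimension $n$, and let $y\in Y$. For $1\le d\le n$ put
$$\eps_d(M;y)=\sup\Big\{\,\frac bq \;\Big|\; \text{the base locus of } |\shO_Y(qM)\otimes\fm_y^b| \text{ has dimension}<d \text{ at } y\Big\}.$$
These are the \emph{successive minima} of Ambro and Ito \cite{AI}, listed in increasing order; see also \cite{FL}. At a smooth point, $\eps_1$ is the Seshadri constant.

\begin{theorem}\label{criterion}
Let $(X,\Delta)$ be a projective klt $\QQ$-pair with $k(K_X+\Delta)$ Cartier, and let $f\colon X\to Y$ be a morphism to a projective variety of dimension $n$. Let $L$ be an ample line bundle, $M$ an ample $\QQ$-divisor and $A$ a line bundle on $Y$. If
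$$A-(k-1)(n+1)L-\Big(\sum_{d=1}^n\frac1{\eps_d(M;y)}\Big)M$$
is ample, then $f_*\shO_X\big(k(K_X+\Delta)\big)\otimes A$ is generated by global sections at $y$.
\end{theorem}

If $L$ is globally generated, then all $\eps_d(L;y)\ge1$. The case $M=L$ thus contains Theorem \ref{PS}, with the same bound. For $L$ merely ample these numbers can be arbitrarily small, but adding $K_Y$ makes them large.

\begin{theorem}\label{minima}
Let $L$ be an ample line bundle on a smooth projective variety $Y$ of dimension $n$. For every rational $t>0$, every $y\in Y$ and every $1\le d\le n$,
$$\eps_d\big(K_Y+(n+1+t)L;\,y\big)\ge d\log\frac{t}{en}.$$
\end{theorem}

The idea of using sections of adjoint bundles to construct further such sections goes back to Siu \cite{Siu} and Demailly \cite{Demailly}. Here it is combined with finite generation \cite{BCHM} and with the length inequality of de Fernex, Ein and Musta\c t\u a \cite{dFEM}. We do not use Fujita's conjecture.

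\medskip
\noindent
{\bf Applications.}
The same results measure how far the conjectured bound for the untwisted sheaves can be from the truth.

\begin{theorem}\label{untwisted}
In the setting of Theorem \ref{main}, let $\tau\ge0$ be such that $\tau L-K_Y$ is nef. Then $f_*\omega_X^{\otimes k}\otimes L^{\otimes l}$ is globally generated in each of the following cases:

\noindent
(i) $l\ge k(n+1)+(\tau+9n)H_n$.

\noindent
(ii) $\tau\ge1$ and $l\ge k(n+1)+C_n\tau^{1-1/n}$, where $C_n$ depends only on $n$.

\noindent
For every $n\ge2$ and every $k\ge 1$, the exponent $1-1/n$ is optimal.
\end{theorem}

For instance, the conjectured bound holds up to an additive $O(n\log n)$ when $-K_Y$ is nef, or when $L=\omega_Y$. Theorem \ref{main}, Variant \ref{several} and Theorem \ref{untwisted} also hold for klt pairs $(X,\Delta)$, with the same proofs. Finally, Variant \ref{jets} extends Theorem \ref{main} to first order jets. For the identity morphism it shows that $2K_Y+lL$ is very ample for $l$ of order $n^2/\log^2n$, whereas the bound in \cite{Demailly} is $2+\binom{3n+1}{n}$.

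\subsection{Direct images of pluri-log-canonical bundles as adjoint sheaves}
In this section we reduce the case of arbitrary $k$ to the case $k=1$.

\medskip
\noindent
{\bf Background.}
It is convenient to name the sheaves to which Koll\'ar's theorems apply.

\begin{definition}\label{adjoint}
Let $P$ be a $\QQ$-Cartier $\QQ$-divisor on a projective variety $Y$. An \emph{adjoint sheaf of weight $P$} is a sheaf $g_*\shO_T(B)$, where $g\colon T\to Y$ is a morphism from a smooth projective variety, and $B$ is a Cartier divisor such that
$$B\sim_\QQ K_T+\Theta+g^*P$$
for a $\QQ$-divisor $\Theta$ with simple normal crossings support and coefficients in $[0,1)$.
\end{definition}

By Bertini's theorem, an additional semiample $\QQ$-divisor on the right can be absorbed into $\Theta$.

\begin{theorem}[{Koll\'ar; see \cite[Theorem 3.2]{Ambro}, \cite[Theorem 6.3]{Fujino}}]\label{kollar}
In the setting of Definition \ref{adjoint}, the sheaves $R^ig_*\shO_T(B)$ are torsion-free on $g(T)$. If $P$ is ample, they have no higher cohomology.
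\end{theorem}

\noindent
{\bf The relative canonical model.}
Part (ii) of the next result is the reduction just mentioned. Part (i) will be used in \S\ref{sec:minima}.

\begin{proposition}\label{model}
Let $(X,\Delta)$ be a projective klt $\QQ$-pair, $f\colon X\to Y$ a morphism to a projective variety of dimension $n$, $L$ an ample line bundle on $Y$, and $r>n+1$ a rational number. When $k(K_X+\Delta)$ is Cartier, put $\shR_k=f_*\shO_X\big(k(K_X+\Delta)\big)$.

\noindent
(i) $\shR_k\otimes L^{\otimes rk}$ is globally generated for all sufficiently divisible $k$.

\noindent
(ii) Every nonzero $\shR_k$ with $k\ge1$ is an adjoint sheaf of weight $-(k-1)rL$.
\end{proposition}

\begin{proof}
{\em Step 1.} We may assume that some $\shR_k$ with $k\ge1$ is nonzero. We may also pass to a log resolution, keeping the effective part of the crepant boundary, since this does not change the $\shR_k$.

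If $A$ is very ample on $Y$, then $\shR_k\otimes A^{\otimes k(n+1)}$ is globally generated by \cite[Variant 1.6]{PS}. The section ring of $K_X+\Delta+(n+1)f^*A$ is finitely generated by \cite[Corollary 1.1.2]{BCHM}. Hence a Veronese subalgebra of $\bigoplus\shR_k$ is finitely generated over $\shO_Y$. Let $\pi\colon Z\to Y$ be its relative Proj. After blowing up, we have a morphism $h\colon X\to Z$ over $Y$ and
$$K_X+\Delta\sim_\QQ h^*Q+E.$$
Here $Q$ is $\pi$-ample, $E\ge0$, and $\Delta+E$ has simple normal crossings support. For divisible $k$, the divisor $kE$ is the relative fixed part of $k(K_X+\Delta)$, and $\shR_k=\pi_*\shO_Z(kQ)$.

For divisible $k'\ge k$ we have
$$\pi_*\big(h_*\shO_X(kE)\otimes\shO_Z(k'Q)\big)\subseteq\shR_{k'}=\pi_*\shO_Z(k'Q).$$
Taking $k'\gg0$ gives $h_*\shO_X(kE)=\shO_Z$. As $0\le\lceil E-\Delta\rceil\le kE$, it follows that
\begin{equation}\label{qlc}
h_*\shO_X(\lceil E-\Delta\rceil)=\shO_Z .
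\end{equation}
Thus $h\colon(X,\Delta-E)\to Z$ makes $Z$ a quasi-log variety with quasi-log canonical class $Q$ and empty non-qlc locus. By the cone and contraction theorems \cite[Theorems 5.6 and 5.10]{Ambro}, every $Q$-negative extremal ray of $\overline{NE}(Z)$ can be contracted.

{\em Step 2.} We claim that $Q+(n+1)\pi^*L$ is nef. The argument is the usual one for bounding nef values, as in \cite{Fujita}. If the claim fails, this divisor is negative on an extremal ray $R$. Then $Q\cdot R<0$, so $R$ has a contraction $\varphi\colon Z\to Z'$. Since $Q$ is $\pi$-ample, $\pi^*L\cdot R>0$, and so the fibers of $\varphi$ are finite over $Y$.

For $1\le j\le n+1$, the divisor $-Q-j\pi^*L$ is $\varphi$-ample, and
$$\lceil E-\Delta\rceil-jf^*L\sim_\QQ K_X+\{\Delta-E\}+h^*(-Q-j\pi^*L).$$
Twisting by sufficiently ample divisors from $Z'$, we get $R^i\varphi_*\pi^*L^{\otimes-j}=0$ for $i>0$ from \eqref{qlc} and Theorem \ref{kollar}.

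Let $p$ be the largest dimension of a fiber of $\varphi$, so that $1\le p\le n$, and let $F$ be a $p$-dimensional component of a fiber. The functor $R^p\varphi_*$ is right exact, hence $H^p(F,\pi^*L^{\otimes-j})=0$. If $\tilde F\to F$ is a resolution, the direct image of $\omega_{\tilde F}$ embeds in $\omega_F$. Denoting by $\tilde L$ the pullback of $L$, duality and Kawamata--Viehweg vanishing give
$$\chi(\tilde F,K_{\tilde F}+j\tilde L)=h^0(\tilde F,K_{\tilde F}+j\tilde L)=0\quad\text{for } j=1,\dots,n+1.$$
This is impossible for a polynomial of degree $p\le n$, and the claim follows.

{\em Step 3.} By the claim, $Q+r\pi^*L$ is ample. Since $\shR_k\otimes L^{\otimes rk}=\pi_*\shO_Z(k(Q+r\pi^*L))$ for divisible $k$, Serre vanishing and Castelnuovo--Mumford regularity give (i).

For (ii), put $B=k(K_X+\Delta)-\lfloor\Delta+(k-1)E\rfloor$. Taking powers shows that every local section of $\shR_k$ vanishes along $\lceil kE\rceil\ge\lfloor\Delta+(k-1)E\rfloor$. Hence $f_*\shO_X(B)=\shR_k$. Moreover,
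$$B\sim_\QQ K_X+\{\Delta+(k-1)E\}+(k-1)h^*(Q+r\pi^*L)-(k-1)rf^*L,$$
and the third term is semiample.
\end{proof}

\subsection{Freeness for direct images via successive minima}
In this section we prove Theorem \ref{criterion}.

\medskip
\noindent
{\bf Multiplier subsheaves.}
Let $\shF=g_*\shO_T(B)$ be as in Definition \ref{adjoint}, with $g$ surjective. For a formal product $\psi=\prod\fa_i^{c_i}$ of nonzero ideal sheaves on $Y$ with exponents in $\QQ_{\ge0}$, put
$$\shF(\psi)=g_*\big(\shO_T(B)\otimes\mathcal J(\Theta,\psi\shO_T)\big)\subseteq\shF,$$
where $\mathcal J$ is the multiplier ideal. On a log resolution $\mu\colon T'\to T$, with $g'=g\circ\mu$ and $\fa_i\shO_{T'}=\shO_{T'}(-A_i)$, this is the direct image of the line bundle given by
\begin{equation}\label{upstairs}
\mu^*B+K_{T'/T}-\Big\lfloor\mu^*\Theta+\sum c_iA_i\Big\rfloor .
\end{equation}
Choose Cartier divisors $M_i$ with $\fa_i\otimes\shO_Y(M_i)$ globally generated. Then the divisors $g'^*M_i-A_i$ are free, so \eqref{upstairs} exhibits $\shF(\psi)$ as an adjoint sheaf of weight $P-\sum c_iM_i$.

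We need a version of the summation formula of Musta\c t\u a \cite{Mustata} and Takagi \cite{Takagi}. The proof uses a resolution in the style of \cite{JM}, with torsion-freeness in place of local vanishing.

\begin{lemma}\label{summation}
For nonzero ideal sheaves $\fa_1,\dots,\fa_p$ and rational $c>0$,
$$\shF\big(\psi\cdot(\fa_1+\dots+\fa_p)^c\big)=\sum\shF\big(\psi\cdot\fa_1^{\lambda_1}\cdots\fa_p^{\lambda_p}\big),$$
where the sum is over all $\lambda_i\in\QQ_{\ge0}$ with $\sum\lambda_i=c$.
\end{lemma}

\begin{proof}
The inclusion $\supseteq$ is clear, and by induction we may take $p=2$. On a common log resolution, $\fa_1$, $\fa_2$ and $\fa_1+\fa_2$ define divisors $C+A_1$, $C+A_2$ and $C$, with $A_1\cap A_2=\emptyset$. Let $\shL$ be the line bundle \eqref{upstairs} for $\psi(\fa_1+\fa_2)^c$, and $\shL_\lambda\subseteq\shL$ the one for $\psi\fa_1^\lambda\fa_2^{c-\lambda}$.

Choose rational numbers $0=\lambda_0<\dots<\lambda_m=c$ such that $\shL_\lambda$ is constant on each open interval $(\lambda_{i-1},\lambda_i)$, and call this sheaf $\shL^i$. It contains $\shL_{\lambda_{i-1}}$ and $\shL_{\lambda_i}$. Differences and sums of inclusions give a complex
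$$0\to\bigoplus_{i=1}^{m-1}\shL_{\lambda_i}\to\bigoplus_{i=1}^m\shL^i\to\shL\to0 .$$
It is exact away from $A_2$, where $\shL_{\lambda_i}=\shL^{i+1}$ and $\shL^1=\shL$. It is also exact away from $A_1$, where $\shL_{\lambda_i}=\shL^i$ and $\shL^m=\shL$. So the cokernel of $\bigoplus g'_*\shL^i\to g'_*\shL$ embeds in $\bigoplus R^1g'_*\shL_{\lambda_i}$, which is torsion-free by Theorem \ref{kollar}. This cokernel is supported on the zero set of $\fa_1\fa_2$, and therefore vanishes.
\end{proof}

\noindent
{\bf The freeness criterion.}
By Proposition \ref{model}(ii), with $r$ close to $n+1$, Theorem \ref{criterion} is a special case of the next statement. The numbers $\delta_d$ in the proof play the role of the deficits in the work of Ein--Lazarsfeld and Helmke on Fujita's conjecture; compare \cite{Helmke}.

\begin{theorem}\label{adjoint_criterion}
Let $\shF$ be an adjoint sheaf of weight $P$ on a projective variety $Y$ of dimension $n$, and let $M$ be an ample $\QQ$-divisor. If $P-\big(\sum_d1/\eps_d(M;y)\big)M$ is ample, then $\shF$ is generated by global sections at $y$.
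\end{theorem}

\begin{proof}
{\em Step 1.} Restriction to $g(T)$ does not decrease $\eps_d$ for $d\le\dim g(T)$, so we may assume that $g$ is surjective and $n\ge1$. Write $\fm=\fm_y$. Choose rational numbers $0<s_1\le\dots\le s_n$ with $s_d<\eps_d(M;y)$ and $P-(\sum1/s_d)M$ ample. For a sufficiently divisible $q$, the base ideal $\fb_d$ of $|\shO_Y(qM)\otimes\fm^{qs_d}|$ has a zero set of dimension $<d$ at $y$. We abbreviate $\beta_d=\fb_d^{1/q}$.

Let $\xi$ be a nonzero linear form on $\shF_y$ that vanishes on $\fm\shF_y$. By Nakayama's lemma, it suffices to find a global section on which $\xi$ is nonzero. Say that $\psi$ \emph{kills} $\xi$ if $\xi(\shF(\psi)_y)=0$. We claim that there is an integer $\rho\ge1$ such that the following hold for all $\psi$ and $d$, and all rational $c\ge0$ and $\eta>0$.
\begin{enumerate}
\item[(a)] If $\psi\fm^{cs_d}$ kills $\xi$, so does $\psi\beta_d^c$.
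\item[(b)] If $\psi\beta_d^\eta$ kills $\xi$, so does $\psi\fm^{d-1+\rho\eta}$.
\item[(c)] $\fm^n$ kills $\xi$.
\end{enumerate}

Part (a) holds because $\fb_d\subseteq\fm^{qs_d}$. For (b), choose nonzero $x_1,\dots,x_{d-1}\in\fm$ generating a reduction of $\fm$ in $\shO_{Y,y}/\fb_d$. For large $\rho$ we have
$$\fm^\rho\subseteq(x_1,\dots,x_{d-1})\fm^{\rho-1}+\fb_d .$$
Testing on valuations shows that $\fm^\rho$ lies in the integral closure of $(x_1^\rho,\dots,x_{d-1}^\rho)+\fb_d$. By Lemma \ref{summation}, $\shF(\psi\fm^{d-1+\rho\eta})_y$ is contained in the sum of the modules
$$\shF\big(\psi\,\fb_d^{\lambda_0/\rho}x_1^{\lambda_1}\cdots x_{d-1}^{\lambda_{d-1}}\big)_y,\qquad\lambda_0+\dots+\lambda_{d-1}=d-1+\rho\eta .$$
If $\lambda_i\ge1$ for some $i\ge1$, this module lies in $x_i\shF_y$. Otherwise $\lambda_0\ge\rho\eta$, and it lies in $\shF(\psi\beta_d^\eta)_y$. This proves (b). Part (c) follows in the same way from a reduction $(x_1,\dots,x_n)$ of $\fm$.

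{\em Step 2.} Fix a small rational $\eta>0$. For $d=n,\dots,0$ we construct $\psi_d$ and $0<\delta_d\le d+\rho\eta$ such that $\psi_d$ does not kill $\xi$, while $\psi_d\fm^{\delta_d}$ does. By (c) we can start with $\psi_n=1$ and $\delta_n=n$.

Given $\psi_d$, let $c_d\ge0$ be the largest integer multiple of $\eta$ such that $\psi_{d-1}:=\psi_d\beta_d^{c_d}$ does not kill $\xi$. By (a) it exists, and $c_ds_d<\delta_d$. By (a) and (b) we can take
$$\delta_{d-1}=\min\{\delta_d-c_ds_d,\ d-1+\rho\eta\}.$$
Summation by parts now gives
$$\sum_{d=1}^nc_d\le\sum_{d=1}^n\frac{\delta_d-\delta_{d-1}}{s_d}\le\frac{\delta_n}{s_n}+\sum_{d=1}^{n-1}\delta_d\Big(\frac1{s_d}-\frac1{s_{d+1}}\Big)\le\sum_{d=1}^n\frac1{s_d}+\frac{\rho\eta}{s_1}.$$

{\em Step 3.} The adjoint sheaf $\shF(\psi_0\beta_1^\eta)$ has weight $P-(\eta+\sum c_d)M$. Since $\rho$ is independent of $\eta$, this weight is ample for small $\eta$, and then $H^1(Y,\shF(\psi_0\beta_1^\eta))=0$. By the choice of $c_1$, the form $\xi$ induces a nonzero form on the stalk at $y$ of $\shF(\psi_0)/\shF(\psi_0\beta_1^\eta)$. This quotient is supported on the zero set of $\fb_1$, in which $y$ is isolated. It therefore has a global section on which $\xi$ is nonzero, and that section lifts to $\shF(\psi_0)\subseteq\shF$.
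\end{proof}

\subsection{Successive minima of adjoint divisors}\label{sec:minima}
Throughout this section $Y$ is smooth and projective of dimension $n$, $L$ is an ample line bundle, $y\in Y$ is a point, and $\fm=\fm_y$. We first note that adding $K_Y$ removes the klt part of a base locus, while lowering the order at $y$ by at most $n$.

\begin{lemma}\label{moving}
Let $D$ be an effective $\QQ$-divisor such that $(Y,D)$ is klt at the generic point of a subvariety $V$. Let $b\ge0$ and $r>n+1$ be rational, and assume $\ord_yD\ge n+b$. Then for sufficiently divisible $q$, some section of $q(K_Y+D+rL)$ has order at least $qb$ at $y$ and does not vanish identically on $V$.
\end{lemma}

\begin{proof}
Let $\mu\colon X\to Y$ be a log resolution of $D$ and $\fm$, and write $K_X+\Gamma=\mu^*(K_Y+D)$. Let $\Delta$ be the part of $\Gamma$ with coefficients in $[0,1)$. Then
$$\mu_*\shO_X\big(q(K_X+\Delta)\big)=I_q\otimes\shO_Y\big(q(K_Y+D)\big),\qquad I_q=\mu_*\shO_X\big(q(\Delta-\Gamma)\big).$$
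The positive part of $\Delta-\Gamma$ is exceptional, so $I_q$ is an ideal sheaf. It is trivial where $(Y,D)$ is klt. The divisor obtained by blowing up $y$ has coefficient at least $b+1$ in $\Gamma$, so $I_q\subseteq\fm^{qb}$. Now apply Proposition \ref{model}(i).
\end{proof}

We also recall the inequality of \cite[Theorem 1.1]{dFEM}. If $V\subset Y$ has codimension $c\ge1$, and $\fa\subset\shO_{Y,V}$ is primary to the maximal ideal, then
\begin{equation}\label{length}
\length(\shO_{Y,V}/\fa)\ge\frac{c^c}{c!\,\operatorname{lct}(\fa)^c}.
\end{equation}

\medskip
\noindent
{\bf Main technical result.}
In the next statement, $0^0=1$.

\begin{theorem}\label{technical}
Let $0<s_1<\dots<s_n$ and $t>0$ be rational numbers such that
\begin{equation}\label{hypothesis}
\binom nd(n-d)^{n-d}\,t^d\prod_{i=d+1}^n\Big(1-\frac{s_d}{s_i}\Big)>(n+s_d)^n\quad\text{for } d=1,\dots,n.
\end{equation}
Then the ample divisor $M=K_Y+(n+1+t)L$ satisfies $\eps_d(M;y)\ge s_d$ for all $d$.
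\end{theorem}

\begin{proof}
The divisor $M$ is ample by the cone theorem. Choose a rational $0<t'<t$ that still satisfies \eqref{hypothesis}, and write $M=K_Y+rL+t'L$, so that $r>n+1$. Let $\mathbf B_d$ be the base locus of $|\shO_Y(qM)\otimes\fm^{qs_d}|$ for sufficiently divisible $q$. We prove that $\dim\mathbf B_d<d$, by descending induction on $d$.

For $d=n$ we have $t'>n+s_n$. Since $L^n\ge1$, there is an effective $D\sim_\QQ t'L$ with $\ord_yD\ge n+s_n$, and Lemma \ref{moving} applies with $V=Y$.

Now let $d<n$, and suppose that $\mathbf B_d$ contains a subvariety $V$ of dimension $d$. Put $s=s_d$, $c=n-d$ and $\shO=\shO_{Y,V}$. For an effective $\QQ$-divisor $D$ and rational $\lambda\ge0$, Lemma \ref{moving} shows:
\begin{equation}\label{nonklt}
\begin{gathered}
\text{if } D\sim_\QQ\lambda M+t'L \text{ and } \ord_yD\ge n+(1+\lambda)s,\\
\text{then } (Y,D) \text{ is not klt at the generic point of } V.
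\end{gathered}
\end{equation}
So vanishing at $y$ forces singularities along all of $V$. We will see that these singularities impose more linear conditions than vanishing at $y$ can account for.

{\em Step 1.} Fix a sufficiently divisible $q$, and choose successively general sections
$$h_i\in H^0\big(Y,\shO_Y(qM)\otimes\fm^{qs_i}\big),\qquad i=n,\dots,d+1.$$
By induction, the common zero set of $h_n,\dots,h_i$ has dimension at most $i-1$. All $h_i$ vanish on $V$, since $\mathbf B_d\subseteq\mathbf B_i$. They therefore form a system of parameters of $\shO$.

Trivialize $qM$ and $qt'L$ by sections that vanish neither at $y$ nor identically on $V$. This identifies $H^0(Y,jqM+mqt'L)$ with a space $R_{j,m}$ of rational functions, regular at $y$ and contained in $\shO$. These spaces increase with $j$ and $m$.

Fix a large integer $m$. For $b\in\mathbb Z$, let $\fa_b\subseteq\shO$ be the ideal generated by all $g\in R_{j,m}$, for all $j\ge0$, such that $\ord_yg\ge b+jqs$. These ideals decrease with $b$, and
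\begin{equation}\label{shift}
\fa_0=\shO,\qquad h_i\,\fa_b\subseteq\fa_{b+q(s_i-s)} .
\end{equation}
In particular, they have finite colength.

Put $\nu=mq(n+s)$. Let $D_1,\dots,D_p$ be the divisors of finitely many such sections generating $\fa_\nu$. For rational $\lambda_i\ge0$ with sum $1$, the divisor $\frac1{mq}\sum\lambda_iD_i$ satisfies the assumptions of \eqref{nonklt}. Lemma \ref{summation}, applied to $\shF=\omega_Y$, then shows that the multiplier ideal of $\fa_\nu^{1/mq}$ is a proper ideal of $\shO$. Hence $\operatorname{lct}(\fa_\nu)\le1/(mq)$, and \eqref{length} gives
$$\length(\shO/\fa_\nu)\ge\frac{(cmq)^c}{c!}.$$

{\em Step 2.} Let $G\subseteq\shO$ be the $\CC$-span of the products $uh^\alpha$, where $u\in R_{0,m}$ and $h^\alpha=\prod_{i>d}h_i^{\alpha_i}$. We bound the dimension of its image in $\shO/\fa_\nu$ from below.

Choose elements $w_1,w_2,\dots$ generating the factors of a composition series of $\shO/(h_{d+1},\dots,h_n)$. Since $L$ is ample, we may take them in $R_{0,m_0}$, with $m_0$ independent of $m$. Refining the filtration by powers of $(h_{d+1},\dots,h_n)$, we obtain a composition series of $\shO/\fa_\nu$ in which each factor is a copy of $\CC(V)$ generated by some $w_\iota h^\alpha$. Multiply these generators by elements of $R_{0,m-m_0}$ whose restrictions to $V$ are linearly independent. The products lie in $G$, and are linearly independent modulo $\fa_\nu$. Since $L^d\cdot V\ge1$, as $m\to\infty$ we get
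\begin{equation}\label{lower}
\dim_\CC G/(G\cap\fa_\nu)\ge(1-o(1))\,\frac{(cmq)^c}{c!}\cdot\frac{(mqt')^d}{d!}.
\end{equation}

{\em Step 3.} We now bound the same dimension from above. Choose an ordered basis of $R_{0,m}$, and consider the pairs $(u,\alpha)$ with $u$ in this basis and $\alpha\in\mathbb N^c$. Order them first by $|\alpha|$, then lexicographically by $\alpha$, and then by $u$. Call $(u,\alpha)$ \emph{$b$-standard} if $uh^\alpha$ is not congruent modulo $\fa_b$ to a $\CC$-linear combination of the preceding products.

A $b$-standard pair is $b'$-standard for all $b'\ge b$. By \eqref{shift}, if $(u,\alpha)$ is $b$-standard and $\alpha'\le\alpha$ componentwise, then
\begin{equation}\label{divide}
(u,\alpha')\ \text{ is }\ \Big(b-q\sum_i(\alpha_i-\alpha'_i)(s_i-s)\Big)\text{-standard}.
\end{equation}
The set $S$ of $\nu$-standard pairs has $\dim_\CC G/(G\cap\fa_\nu)$ elements.

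Put $\nu'=\nu+q\sum_{i>d}(s_i-s)$, and let $S'$ be the set of pairs $(u,\alpha)$ that are $(\nu'-qs|\alpha|)$-standard. The products indexed by $S'$ are linearly independent modulo $\fm^{\nu'}$. Indeed, a linear combination whose last term is $uh^\alpha$ belongs to $R_{|\alpha|,m}$. If it had order at least $\nu'$ at $y$, it would lie in $\fa_{\nu'-qs|\alpha|}$, contrary to the definition of $S'$. Therefore
\begin{equation}\label{upper}
|S'|\le\binom{\nu'+n-1}{n}=(1+o(1))\,\frac{(mq(n+s))^n}{n!}.
\end{equation}

It remains to compare $S$ and $S'$. Put $\theta_i=1-s/s_i$. Given $(u,\alpha)\in S$ and a point $x$ of the cube $\alpha+[0,1)^c$, let $\alpha'_i=\lfloor\theta_ix_i\rfloor$. Then $\alpha'\le\alpha$ and $\alpha'_i\le\theta_i(\alpha_i+1)$. The last inequality can be rewritten as
$$(\alpha_i-\alpha'_i)(s_i-s)\ge s\alpha'_i-(s_i-s).$$
By \eqref{divide}, $(u,\alpha')\in S'$. So for each $u$, the map $x\mapsto(\theta_ix_i)$ sends the union of the unit cubes indexed by $S$ into the union of those indexed by $S'$. Comparing volumes, $|S'|\ge|S|\prod\theta_i$.

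Combining this with \eqref{lower} and \eqref{upper}, and letting $m\to\infty$, we obtain
$$\binom nd\,c^c\,t'^d\prod_{i>d}\theta_i\le(n+s)^n,$$
contradicting the choice of $t'$.
\end{proof}

\noindent
{\bf Special cases.}
Two choices of the numbers $s_d$ make the product in \eqref{hypothesis} telescope. The first one gives Theorem \ref{minima}.

\begin{corollary}\label{special}
Let $\ell,t>0$ be rational, and let $M=K_Y+(n+1+t)L$.

\noindent
(i) If $t\ge ne^{1+\ell}$, or if $t\ge en(1+\ell)^n$, then $\eps_d(M;y)\ge d\ell$ for all $d$. In particular, $\sum_d1/\eps_d(M;y)\le H_n/\ell$.

\noindent
(ii) If $\ell\ge5/2$, if $N$ is an integer with $N\ell\ge4n$, and if $t>Ne^{1+\ell}$, then $\eps_d(M;y)\ge d\ell(1+d/N)$ for all $d$. In particular, $\sum_d1/\eps_d(M;y)\le H_N/\ell$.
\end{corollary}

\begin{proof}
For (i), take $s_d=d\ell$. The product in \eqref{hypothesis} equals $\binom nd^{-1}$, and $n^n/(n-d)^{n-d}<(en)^d$. So it suffices that $t^d\ge(en)^d(1+d\ell/n)^n$, which follows from either assumption.

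For (ii), take $s_d=d\ell(1+d/N)$. Then $\ell/s_d=1/d-1/(d+N)$, which gives the bound on the sum. Moreover,
$$\prod_{i=d+1}^n\Big(1-\frac{s_d}{s_i}\Big)\ge\prod_{i=d+1}^\infty\frac{(i-d)(N+i+d)}{i(N+i)}=\binom{N+2d}{d}^{-1}\ge\frac{d!}{(N+2d)^d}.$$
Since $\binom nd(n-d)^{n-d}\ge n^n/(d!\,e^d)$, it suffices to check that
$$(N+2d)(1+s_d/n)^{n/d}\le Ne^\ell .$$
Put $z=d\ell/(2n)$, so that $0<z\le\ell/2$ and $2d/N\le z$. Then $1+s_d/n\le(1+z)^2$, and the left side is at most $N(1+z)^{1+\ell/z}$. From $2/\ell+z/\ell^2\le1$ we get $(1+z/\ell)^2\le1+z$. Hence
$$\log(1+z)\le\frac z{\sqrt{1+z}}\le\frac{\ell z}{\ell+z},$$
which is the required inequality.
\end{proof}

\subsection{Effective freeness for arbitrary ample line bundles}\label{sec:effective}
We now combine the two previous sections.

\begin{proof}[Proof of Theorem \ref{main} and Variant \ref{several}]
Let $a\ge1$ and $N=n$, or else let $a=1$ and $N\ge7$ with $NH_N\ge4n$. Put $\ell=H_N/a$; in the second case $\ell\ge H_7>5/2$. If $\gamma$ is Euler's constant, then $H_N<\log(N+1)+\gamma$ and $e^{1+\gamma}<5$. So there is a rational $t$ with
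$$Ne^{1+\ell}<t<5N(N+1)^{1/a}.$$
By Corollary \ref{special}, the divisor $M=K_Y+(n+1+t)L$ satisfies $\sum_d1/\eps_d(M;y)\le a$ at every point $y$. On the other hand,
$$aK_Y+lL-(k-1)(n+1)L-aM=\big(l-(k+a-1)(n+1)-at\big)L$$
is ample in the stated range. Theorem \ref{criterion} thus applies with $A=aK_Y+lL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{untwisted}, (i) and (ii)]
With $M$ as in Corollary \ref{special}(i), the divisor $(\tau+n+1+t)L-M$ is nef. So Theorem \ref{criterion} gives global generation as soon as
$$l>(k-1)(n+1)+\frac{H_n}{\ell}\,(\tau+n+1+t).$$
For (i), take $\ell=1$ and $t=8n$, and use $H_n\le n$. For (ii), take $\ell=\lceil\tau^{1/n}\rceil$ and $t=3n(1+\ell)^n$.
\end{proof}

Small changes in the argument give the statement about jets.

\begin{variant}\label{jets}
In the setting of Theorem \ref{main}, put $\shG=f_*\omega_X^{\otimes k}\otimes\omega_Y\otimes L^{\otimes l}$ with $l\ge k(n+1)+14N(N+1)$. Then $H^0(Y,\shG)\to\shG/\fm_y\fm_{y'}\shG$ is surjective for all $y,y'\in Y$, distinct or not. In particular, $2K_Y+lL$ is very ample for $l\ge n+1+14N(N+1)$.
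\end{variant}

\begin{proof}
If $y\ne y'$, use $\fm=\fm_y\fm_{y'}$ throughout, together with the semilocal ring at the two points and the smaller of the two orders of vanishing. The only numerical change is a factor $2$ in \eqref{upper}, which is absorbed by doubling $t$.

If $y=y'$, let $\xi$ in the proof of Theorem \ref{adjoint_criterion} vanish only on $\fm^2\shF_y$. Then (b) and (c) hold with the exponent of $\fm$ increased by $1$, because the integer parts of the exponents of the $x_i$ now add up to at least $2$ in the relevant terms. The bound for $\sum c_d$ increases by $1/s_1$. Since $\eps_1(M;y)\ge\ell$ in Corollary \ref{special}, it is enough to take $\ell=H_N+1$, and we have $e^{2+\gamma}<14$.
\end{proof}

\noindent
{\bf Example: the contribution of $K_Y$ is necessary.}
To finish the proof of Theorem \ref{untwisted}, we adapt Miranda's construction \cite[Example 5.2.1]{Lazarsfeld}. The morphisms in this example are not surjective, which \cite[Conjecture 1.3]{PS} allows.

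Fix $m>n\ge2$, and let $C\subset\PP^n$ be the subscheme defined by
$$F_i=x_0x_{i+1}^{m-1}-x_i^m,\qquad i=1,\dots,n-1.$$
It meets $x_0=0$ in one point, so it is a complete intersection curve of degree $m^{n-1}$. It contains the rational curve given by $x_0=1$ and $x_i=z^{(m-1)^{n-i}m^{i-1}}$, which has the same degree. Hence $C$ is integral and rational, with a point of multiplicity $(m-1)^{n-1}$ at $z=0$.

Let $F_0$ be a general form of degree $m$. Blowing up the $m^n$ base points of $\langle F_0,\dots,F_{n-1}\rangle$ gives a smooth variety $Y$ and a morphism $\pi\colon Y\to\PP^{n-1}$ having $C$ as a fiber. We claim that all fibers are irreducible curves. Every other fiber has the form $S\cap\{F_0=F\}$, where $F\in\langle F_1,\dots,F_{n-1}\rangle$ and $S$ is the surface defined by a hyperplane in this space. The surface $S$ is integral, since its hypersurface section $C$ is. By \cite{Benoist}, the forms of degree $m$ that do not cut an irreducible curve on a given integral surface have codimension at least $m-1\ge n$. As the pairs $(S,F|_S)$ depend on $n-1$ parameters, the claim holds for general $F_0$.

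An exceptional divisor $E$ has degree $1$ on each fiber, while
$$K_Y\cdot C=m^{n-1}\big((n-1)m-n-1\big)<\tau:=nm^n.$$
So $E$ and $\tau E-K_Y$ are $\pi$-ample. For $L=\shO_Y(E)\otimes\pi^*\shO(b)$ with $b\gg0$, both $L$ and $\tau L-K_Y$ are ample.

Let $f\colon\PP^1\to Y$ be the normalization of $C$. The sheaf $f_*\omega_{\PP^1}^{\otimes k}\otimes L^{\otimes l}$ needs $(m-1)^{n-1}$ generators at $f(0)$, but it has only $\max\{l-2k+1,0\}$ independent sections. Global generation therefore forces
$$l\ge2k-1+(m-1)^{n-1}.$$
As $m\to\infty$, the right side grows like a positive multiple of $\tau^{1-1/n}$. This shows that the exponent in Theorem \ref{untwisted} is optimal, and that $\omega_Y$ cannot be omitted from Theorem \ref{main}.

\begin{question}
Does Theorem \ref{main} hold for all $l\ge(k+1)(n+1)$, as projective space suggests, or at least with an error term linear in $n$? We have not been able to decide this. In our argument the loss comes from the harmonic sum $H_n$, which is produced by Theorem \ref{criterion} when the successive minima grow linearly in $d$.
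\end{question}

\end{document}
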